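\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,float,algorithm,algpseudocode,hyperref}
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vol}{\operatorname{vol}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title{Letting Cells Collapse:\\ Semi-Discrete Optimal Transport in\\ Polylogarithmically Many Newton Steps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider two discrete forms of the Monge--Amp\`ere equation: (1) optimal transport with quadratic cost from a log-concave density on a convex body to $n$ weighted points, which asks for a power diagram with prescribed cell masses; and (2) the Dirichlet problem of Oliker and Prussner. In practice both are solved by a few damped Newton steps, but the known worst-case guarantees are polynomial in $n$. We give a Newton method that solves both problems in a number of steps that is polynomial in the dimension and polylogarithmic in $n$, the inverse accuracy, and the geometric condition parameters. The method allows cells to collapse, and an amortized analysis shows that they carry little mass. As a corollary, the optimal transport from the uniform measure on a convex polygon, and the planar Dirichlet problem, can be computed to high accuracy in nearly linear time. The best previous bound we know for planar transport is $\widetilde O(n^3)$.
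\end{abstract}

\section{Introduction}

Semi-discrete optimal transport moves a continuous distribution onto finitely many points at minimum cost. It is a basic tool in geometry processing and computational physics \cite{Mer11,dGBOD12,Lev15,GM18}. For the quadratic cost, the optimal map is described by a power diagram whose cells have prescribed masses \cite{AHA98}. The Jacobian of the masses with respect to the weights of the diagram is a graph Laplacian. A Newton step therefore costs one diagram computation and one Laplacian solve, and in the plane both take nearly linear time.

What has been missing is a good bound on the number of steps. The damped Newton method \cite{Mir15,KMT19} shortens each step until no cell becomes too small. It converges globally, and it typically needs few iterations even on very large inputs. However, its guaranteed rate degrades with the mass of the smallest cell, which is at most $1/n$. A single endangered cell can hold back all the others.

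Interior point methods have a similar difficulty, since one coordinate can force a short step. Vladu \cite{Vla25} overcame it for problems involving M-matrices. There, all entries of the vector that limits the step have the same sign. A signed sum, which a scalar potential controls, thus becomes a norm, and following the potential along the path shows that bad steps are rare. Liu, Sidford and Tu \cite{LST26} have since reached polylogarithmically many steps for M-matrix scaling, by an $\ell_\infty$ argument.

In this paper we study power diagrams, with an argument that resembles Vladu's in combining a sign property and an amortized analysis. Given distinct \emph{sites} $y_1,\dots,y_n\in\R^d$, \emph{weights} $w\in\R^n$ and a domain $\Omega$, write
\[
\ell_i(x)=\ip{x}{y_i}+w_i,\qquad u_w=\max_i\ell_i,\qquad C_i(w)=\{x\in\Omega:\ell_i(x)=u_w(x)\}.
\]
The \emph{cells} $C_i(w)$ form a power diagram. We study the following two problems.

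\paragraph{Semi-Discrete Transport (\texttt{OT}).}
\begin{itemize}
\item \textbf{Input:} A convex body $\Omega\subset\R^d$, a positive, continuous, log-concave probability density $\rho$ on $\Omega$, sites $y_i$, masses $\nu_i>0$ with sum $1$, and $\eps>0$.
\item \textbf{Output:} Weights $w$ with $\|G(w)-\nu\|_1\le\eps$, where $G_i(w)=\int_{C_i(w)}\rho$.
\end{itemize}

\paragraph{Dirichlet Monge--Amp\`ere Problem (\texttt{MA}).}
\begin{itemize}
\item \textbf{Input:} Distinct points $z_1,\dots,z_m$ on the boundary of their convex hull $P\subset\R^d$, values $\phi_1,\dots,\phi_m$, sites $y_i$ in the interior of $P$, masses $\nu_i>0$ with sum $1$, and $\eps>0$.
\item \textbf{Output:} Heights $\psi_i$ such that the lower convex envelope $\psi$ of the points $(y_i,\psi_i)$ and $(z_j,\phi_j)$ satisfies $\sum_i|\vol\partial\psi(y_i)-\nu_i|\le\eps$.
\end{itemize}

Aurenhammer, Hoffmann and Aronov \cite{AHA98} formulated \texttt{OT} as a concave maximization problem. Coordinate methods solve it with $O(n^3/\eps)$ single-weight updates, up to geometric constants \cite{Kit14,MT21}. Agarwal, Raghvendra, Shirzadian and Yao gave combinatorial algorithms that compute a transport plan of additive error $\eps$ in time $n^{O(d)}\log(1/\eps)$, and in time $O(n^4\log n\log(1/\eps))$ in the plane \cite{ARSY24a,ARSY24b}. Cutting plane methods \cite{JLSW20} applied to the concave formulation use $\widetilde O(n)$ diagrams and $\widetilde O(n^3)$ further operations. These methods allow more general densities than ours. However, we know of no better high-accuracy bound even for the uniform measure on a square.

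\texttt{MA} is the discretization introduced by Oliker and Prussner \cite{OP88}, who solved it by a monotone coordinate method followed by a local Newton phase. Its convergence to the continuous solution is analyzed in \cite{NZ19}. Here too we know of no high-accuracy algorithm that uses a sublinear number of diagram computations.

\subsection{Our Results}

Throughout, $n,d\ge2$ and $\eps\le1/2$. A \emph{Newton step} consists of two evaluations of the cell masses and their Jacobian, and one approximate solve of a symmetric diagonally dominant (SDD) system in the Jacobian. A \emph{tightening} computes $\min_{x\in\Omega}(u_w(x)-\ip{x}{y_i})$ for all $i$, that is, it raises every plane until it touches $u_w$.

\begin{thm}\label{thm:ot}
Consider an instance of \texttt{OT} in which $\Omega$ lies between two given concentric balls with ratio of radii $R$, the density satisfies $\max\rho\le\kappa\min\rho$, and the ratio of the largest to the smallest distance between sites is at most $\Delta$. Let $L=d\log(dnR\Delta\kappa/\eps)$. The instance can be solved with $O(L^2\log(1/\eps))$ Newton steps and $O(\log(1/\eps))$ tightenings.
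\end{thm}

\begin{thm}\label{thm:ma}
Consider an instance of \texttt{MA} in which $P$ lies in the unit ball, $|\phi_j|\le U$ for some $U\ge1$, and every site is at distance at least $\sigma$ from the other sites and from $\partial P$. Let $L=d^2\log(dnmU/(\sigma\eps))$. The instance can be solved with $O(L^2\log(1/\eps))$ Newton steps and $O(\log(1/\eps))$ tightenings.
\end{thm}

Both results come from Algorithm \ref{alg}. It \emph{deletes} a site by setting its weight to $-\infty$, and the other sites are called \emph{live}. In the output, $-\infty$ can be replaced by any sufficiently negative number. The routine \textsc{Revive} uses one tightening to give every site a tiny cell. The parameters $t_0$ and $\tau$ are fixed in \eqref{eq:params}, and the notation for \texttt{MA} is explained in Section \ref{sec:ma}.

\begin{algorithm}[H]
\caption{Path following with deletions.}\label{alg}
\begin{algorithmic}[1]
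\State $w\gets 0$ for \texttt{OT}, and $w\gets(-\infty,\dots,-\infty)$ for \texttt{MA}
\While{$\|G(w)-\nu\|_1>\eps$} \Comment{One phase.}
\State $b\gets\min\{G(w),\nu\}$, \ $\delta\gets\nu-b$
\State $w\gets\text{\textsc{Revive}}(w)$, \ $t\gets t_0$
\While{$t<1/2$} \Comment{One Newton step.}
\State $s\gets b+t\delta$, and delete every live site $i$ with $G_i(w)<s_i/2$
\State Compute the masses $G$ and the Jacobian $H$ on the set $S$ of live sites
\State $e\gets(G-s_S)_+$, \ $\lambda\gets\min\{\tau t,\frac12-t\}$
\State $\beta\gets\lambda\|\delta_S\|_1/\|e\|_1$ for \texttt{OT}, and $\beta\gets\lambda$ for \texttt{MA}
\State $q\gets\lambda\delta_S-\beta e$ \Comment{The requested change in mass.}
\State Find $h\in\R^S$ with $|Hh-q|\le\frac13\tau^2t\eps\,G$ pointwise \label{line:solve}
\State $w_S\gets w_S+h$, \ $t\gets t+\lambda$
\EndWhile
\EndWhile
\State \Return $w$
\end{algorithmic}
\end{algorithm}

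Standard convex hull algorithms and SDD solvers turn these iteration bounds into running times (Appendix \ref{sec:solver}). As is usual in computational geometry, we count operations on real numbers.

\begin{cor}\label{cor:time}
Fix $d$. Consider \texttt{OT} for the uniform measure on a polytope given by $m$ inequalities, or \texttt{MA} with $m$ boundary points, and let $N=n+m$. Either problem can be solved in expected time
\[
N^{\lceil d/2\rceil}\cdot(L\log N)^{O(1)}.
\]
In particular, the running time in the plane is nearly linear in the size of the input.
\end{cor}

The factor $N^{\lceil d/2\rceil}$ is the worst-case size of a single diagram. A solution of \texttt{OT} also gives a transport plan with exact marginals. Indeed, the cells are an optimal plan for their own masses \cite{AHA98}, and it remains to reroute mass $\eps/2$. If all squared distances between $\Omega$ and the sites are at most $D$, rerouting changes the cost by at most $\eps D/2$. The optimal costs for $G(w)$ and for $\nu$ differ by at most the same amount, so the plan is within $\eps D$ of optimal.

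\subsection{Notation, Terminology, and Overview of the Method}

We describe the argument informally for \texttt{OT}. Suppose that we ask for the masses to change by a vector $q$ with sum zero, and solve $Hh=q$. The mass $G_i(w+h)$ can be far from its linear prediction $G_i+q_i$, because the combinatorics of the diagram may change completely during the step.

The error, however, has a sign. By Pr\'ekopa's theorem, each $G_i$ is a log-concave function of the weights. So a cell can \emph{exceed} its prediction by at most $q_i^2/G_i$. The cells partition $\Omega$, so the errors sum to zero, and therefore
\begin{equation}\label{eq:informal}
\|G(w+h)-G-q\|_1\le 2\sum_i q_i^2/G_i .
\end{equation}
No geometric quantity appears in this bound. The passage from a signed sum to a norm plays the role that the identity $\sum_i v_i^3=\|v\|_3^3$ for $v\ge0$ plays in \cite{Vla25}.

If all masses are near $1/n$ and each is asked to change by a fraction $\tau$, the error in \eqref{eq:informal} is $O(\tau^2)$. It might all fall on one cell. Thus \eqref{eq:informal} protects every cell only when $\tau=O(n^{-1/2})$. We take much longer steps and accept the damage. A cell that falls too far behind is deleted, which by the M-matrix sign pattern can only enlarge the other cells.

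The deleted sites must eventually return. They can all be reinserted at negligible cost, but only with tiny cells, which the errors caused by large cells could wipe out again. For this reason we move toward the target along a straight line with parameter $t$, starting at a tiny value and multiplying it by $1+\tau$ in each step. Let $E$ be the $\ell_1$ error at the start of the phase. The error of the step at time $t$ is $O(\tau^2tE)$. Every cell is then scheduled to hold at least a $t$ fraction of its target, so a unit of error destroys at most $O(1/t)$ units of target mass. The factors of $t$ cancel, and each step costs $O(\tau^2E)$. There are $O(L/\tau)$ steps, so for $\tau$ a small multiple of $1/L$ the phase loses only a small fraction of $E$, while it gains $E/2$.

Several ingredients have earlier sources. Log-concavity of the masses appears in the theory of discrete choice \cite{CN91}. Inequalities of Brunn--Minkowski type have been used for the structure and stability of our two problems \cite{GLSY16,NZ19,DM23}. Rescaled Voronoi diagrams are a known way to initialize Newton's method \cite{Mey19}. Removing or perturbing the few coordinates that obstruct a long step, and charging them to a potential, comes from the electrical flow literature \cite{CKMST11,Mad13}. To our knowledge, the estimate \eqref{eq:informal} and its use with deletions are new.

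\section{Preliminaries}

Operations and inequalities between vectors are pointwise, and $v_+=\max\{v,0\}$. We write $B(x,r)$ for a Euclidean ball. Replacing $\nu$ by $(1-\eps/4)\nu+\eps/(4n)$ and then halving $\eps$, we may assume that $\nu_i\ge\eps/(2n)$ for all $i$.

\subsection{Power Diagrams}

A deleted site has an empty cell. Since the sites are distinct, different cells meet in sets of measure zero.

\begin{fact}\label{fact}
Let $\Omega$ be a convex body with a positive continuous density $\rho$.
\begin{enumerate}
\item If $w,w'$ have the same live sites and $\eta\in[0,1]$, then
\[
(1-\eta)C_i(w)+\eta C_i(w')\subseteq C_i((1-\eta)w+\eta w').
\]
\item Deleting some of the sites can only enlarge the remaining cells. Their total gain in mass is at most the mass of the deleted cells.
\item If all live cells have positive mass, then the live masses are differentiable in the live weights. The Jacobian $H$ is the Laplacian with edge weights
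\[
a_{ij}=\frac{1}{\|y_i-y_j\|}\int_{C_i\cap C_j}\rho\,d\mathcal H^{d-1},
\]
that is, $(Hh)_i=\sum_{j\ne i}a_{ij}(h_i-h_j)$.
\end{enumerate}
\end{fact}

The first item holds because the inequalities $\ell_i(x)\ge\ell_j(x)$ are linear in $(x,w)$. The second is immediate. The third is the standard variation formula for power diagrams \cite{GLSY16}; see also \cite{KMT19}.

We also use Pr\'ekopa's theorem \cite{Pre73}: if $F(x,t)$ is a log-concave function on $\R^d\times\R$, then $t\mapsto\int F(x,t)\,dx$ is log-concave.

\section{Semi-Discrete Transport}\label{sec:ot}

\subsection{Setting up the Path}

Translating or scaling either the domain or the sites only reparametrizes the weights. We may therefore assume that
\[
B(0,1/R)\subseteq\Omega\subseteq B(0,1),\qquad \|y_i\|\le\frac1{2R},\qquad \|y_i-y_j\|\ge\sigma:=\frac1{2R\Delta}\quad(i\ne j).
\]
Let $\gamma=\eps/400$. The following lemma is proved in Appendix \ref{sec:deferred}.

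\begin{lem}[revival]\label{lem:revive}
There is an explicit $\theta\in(0,1]$ with $\log(1/\theta)=O(L)$ for which the following holds. Given weights $w$ with at least one live site, one tightening yields finite weights $w'=\text{\textsc{Revive}}(w)$ such that $G_i(w')\ge\max\{(1-\gamma)G_i(w),\theta\}$ for all $i$.
\end{lem}

We set
\begin{equation}\label{eq:params}
t_0=\gamma\theta,\qquad \Lambda=\ln(1/t_0)=O(L),\qquad \tau=\frac1{1600\Lambda}.
\end{equation}
Every step of a phase except the last multiplies $t$ by $1+\tau$. A phase therefore has at most $2\Lambda/\tau=O(L^2)$ steps.

Fix a phase. Let $g$ be the vector of masses at its start, before revival, and let $E=\|g-\nu\|_1>\eps$. Recall that $b=\min\{g,\nu\}$ and $\delta=\nu-b$. The path we follow is the \emph{schedule} $s(t)=b+t\delta$. It is nondecreasing in $t$, and
\begin{equation}\label{eq:sched}
t\delta\le t\nu\le s(t)\le\nu .
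\end{equation}

\subsection{The Error of a Newton Step}

In the next two lemmas all vectors are indexed by the live sites, and $\rho$ need not have total mass $1$.

\begin{lem}[tangent bound]\label{lem:tangent}
Suppose that all live masses $G_i=G_i(w)$ are positive. For any $h$, with $\widehat q=Hh$,
\[
G_i(w+h)\le G_i\exp(\widehat q_i/G_i).
\]
\end{lem}

\begin{proof}
The set $\{(x,\alpha):x\in C_i(w+\alpha h)\}$ is convex by Fact \ref{fact}. The product of its indicator with $\rho(x)$ is therefore log-concave. By Pr\'ekopa's theorem, $\alpha\mapsto\ln G_i(w+\alpha h)$ is concave, with the value $-\infty$ allowed. Its derivative at $0$ is $\widehat q_i/G_i$. The claim says that at $\alpha=1$ this function lies below its tangent at $0$.
\end{proof}

\begin{lem}[Newton error]\label{lem:newton}
Suppose in addition that $\widehat q\le G$, and let $r=G(w+h)-G-\widehat q$. Then
\[
\|r_+\|_1\le\sum_i\widehat q_i^{\,2}/G_i\qquad\text{and}\qquad \|(-r)_+\|_1\le\sum_i\widehat q_i^{\,2}/G_i .
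\]
\end{lem}

\begin{proof}
We have $\exp(x)\le1+x+x^2$ for all $x\le1$. Lemma \ref{lem:tangent} thus gives $r_i\le\widehat q_i^{\,2}/G_i$, which proves the first bound. The total mass does not change, and $\widehat q$ has sum zero because $H$ is a Laplacian. Hence $\sum_ir_i=0$, and the two norms are equal.
\end{proof}

This already gives an explicit region of quadratic convergence for the undamped method. Let $\nu_{\min}=\min_i\nu_i$.

\begin{cor}
If $\|G(w)-\nu\|_1\le\alpha\nu_{\min}$ with $\alpha\le1/4$, and $Hh=\nu-G(w)$, then $\|G(w+h)-\nu\|_1\le3\alpha^2\nu_{\min}$.
\end{cor}

\begin{proof}
All masses are at least $\frac34\nu_{\min}$, so Lemma \ref{lem:newton} applies. It bounds the new error by $2(\alpha\nu_{\min})^2/(\frac34\nu_{\min})$.
\end{proof}

Restricting the algorithm to such a region would force short steps. We now analyze the long ones.

\subsection{Amortized Analysis Using a Potential Function}

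Define the \emph{shortfall} $f=(s(t)-G(w))_+$ for all sites, including deleted ones. Our potential is
\begin{equation}\label{eq:phi}
\Phi=\sum_{i=1}^n\nu_i\min\Big\{\frac12,\ \frac{f_i}{s_i(t)}\Big\}.
\end{equation}
A deleted site contributes $\nu_i/2$. By \eqref{eq:sched} we have $f_i\le s_i(t)\le\nu_i$. Considering the two cases of the minimum gives
\begin{equation}\label{eq:short}
\|f\|_1\le2\Phi .
\end{equation}

So that we can reuse the analysis in Section \ref{sec:ma}, we isolate what it needs. Call a step \emph{regular} if, after its deletions,
\[
0\le\beta\le1,\qquad \beta^2\|e\|_1\le2\lambda^2E,\qquad \|G\|_1\le3 .
\]

\begin{lem}\label{lem:step}
In a regular step at time $t$, the new live masses are $G+q+r^+-r^-$, where $r^+,r^-\ge0$ and $\|r^+\|_1,\|r^-\|_1\le8\tau^2tE$.
\end{lem}

\begin{proof}
The sites that survive the deletions had mass at least $s_i/2$, and the deletions did not decrease it. So $G_i\ge s_i/2\ge t\nu_i/2\ge t\delta_i/2$ on $S$, and these masses are positive. The vector $q$ is the difference of the nonnegative vectors $\lambda\delta_S$ and $\beta e$, and $e\le G$. Using $\|\delta\|_1\le E$, $t\le1/2$ and $\lambda\le\tau t$, we get
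\[
\sum_{i\in S}\frac{q_i^2}{G_i}\le\lambda^2\sum_{i\in S}\frac{\delta_i^2}{G_i}+\beta^2\|e\|_1
\le\frac{2\lambda^2E}{t}+2\lambda^2E\le\frac{3\lambda^2E}{t}\le3\tau^2tE .
\]
Let $\widehat q=Hh=q+\xi$. Line \ref{line:solve} guarantees $|\xi|\le\frac13\tau^2t\eps\,G$. Since $\|G\|_1\le3$ and $\eps<E$, this gives
\[
\|\xi\|_1\le\tau^2tE,\qquad\sum_{i\in S}\xi_i^2/G_i\le\tfrac12\tau^2tE .
\]
Consequently $\sum_i\widehat q_i^{\,2}/G_i\le7\tau^2tE$. Moreover $q_i\le\tau t\delta_i\le2\tau G_i$, so $\widehat q\le G$. Apply Lemma \ref{lem:newton}, and let $r^+$ and $r^-$ be the positive and negative parts of $r+\xi$.
\end{proof}

\begin{lem}[potential bound]\label{lem:potential}
As long as all steps of the phase have been regular, $\Phi\le E/50$. The sum of $\|r^+\|_1$ over these steps is at most $E/100$.
\end{lem}

\begin{proof}
We bound the initial value, and then the effect of deletions and of weight updates.

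After revival, $G_i$ is at least both $(1-\gamma)b_i$ and $\theta$. It is therefore at least their convex combination:
\[
G_i\ge(1-\gamma)^2b_i+\gamma\theta\ge(1-2\gamma)(b_i+t_0)\ge(1-2\gamma)s_i(t_0).
\]
So initially $\Phi\le2\gamma\le E/200$.

A site is deleted only when $f_i/s_i>1/2$, so its term in \eqref{eq:phi} does not change. The other masses do not decrease. Thus deletions do not increase $\Phi$.

Now consider the update of $w$ and $t$, and mark the new values with primes. For a live site, $s_i'=s_i+\lambda\delta_i$ and $G_i'\ge G_i+\lambda\delta_i-\beta e_i-r_i^-$. Since $\beta\le1$,
\[
s_i'-G_i'\le s_i-G_i+(G_i-s_i)_++r_i^-=f_i+r_i^- .
\]
As $s_i'\ge s_i\ge t\nu_i$, the term of this site increases by at most $\nu_ir_i^-/s_i\le r_i^-/t$. The terms of deleted sites do not change. By Lemma \ref{lem:step},
\[
\Phi'-\Phi\le\|r^-\|_1/t\le8\tau^2E .
\]
Over at most $2\Lambda/\tau$ steps, these increases add up to at most $16\Lambda\tau E=E/100$. The same sum bounds the total of $\|r^+\|_1$.
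\end{proof}

We can now prove the iteration bound.

\begin{proof}[Proof of Theorem \ref{thm:ot}]
The masses always have sum $1$, and so $\|\delta\|_1=E/2$. Since $\|s(t)\|_1\le1$, some site has $G_i\ge s_i$ and survives the deletions. After the deletions,
\[
\|e\|_1\ge\sum_{i\in S}(G_i-s_i)\ge1-\|s(t)\|_1=(1-t)\|\delta\|_1\ge\|\delta\|_1/2>0 .
\]
Hence $\beta$ is well defined, $\beta\le2\lambda\le1$, and $\beta^2\|e\|_1\le2\lambda\cdot\lambda\|\delta\|_1\le2\lambda^2E$. So every step is regular. The choice of $\beta$ makes $q$ sum to zero. The graph of $H$ is connected by Lemma \ref{lem:cond}, so the system in line \ref{line:solve} is solvable.

At the end of the phase $t=1/2$, and $(\nu-G)_+\le\delta/2+f$. By \eqref{eq:short} and Lemma \ref{lem:potential},
\[
\|G-\nu\|_1=2\|(\nu-G)_+\|_1\le\|\delta\|_1+4\Phi\le\frac E2+\frac{4E}{50}\le\frac34E .
\]
The initial error is at most $2$. There are therefore $O(\log(1/\eps))$ phases, each with one tightening and $O(L^2)$ Newton steps.
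\end{proof}

\section{The Dirichlet Problem}\label{sec:ma}

To express \texttt{MA} with power diagrams, put $w_i=-\psi_i$, and treat each $z_j$ as a \emph{boundary site} with the fixed weight $-\phi_j$. Let
\[
u_\partial(x)=\max_j(\ip{x}{z_j}-\phi_j),\qquad u_w=\max\{u_\partial,\ell_1,\dots,\ell_n\}.
\]
Cells are now taken in $\Omega=\R^d$ with Lebesgue measure. A nonempty cell $C_i(w)$ equals $\partial\psi(y_i)$. If $C_i(w)$ is empty, then $y_i$ is not a vertex of the envelope and $\partial\psi(y_i)$ has volume zero. In both cases $G_i(w):=\vol C_i(w)=\vol\partial\psi(y_i)$.

We first discard the boundary sites that attain the maximum in $u_\partial$ only on a set of measure zero. This changes neither $u_\partial$ nor $P$, because the vertices of $P$ are retained. From now on, all vectors are indexed by the interior sites. The matrix $H$ is the principal submatrix of the Laplacian on the live interior sites, and it is SDD.

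The cells of the interior sites are bounded, since the $y_i$ lie in the interior of $P$. Their total volume is no longer conserved. Fortunately it deviates from its linear prediction in the harmless direction.

\begin{lem}\label{lem:newton-ma}
Lemmas \ref{lem:tangent} and \ref{lem:newton} also hold for \texttt{MA}.
\end{lem}

\begin{proof}
The region on which a retained boundary site $z_j$ attains $u_\partial$ has nonempty interior. It is invariant under translation along an outer normal of $P$ at $z_j$, so it has infinite volume. The interior cells remove only a bounded part of it.

Restrict the diagram to a ball $B(0,M)$ whose interior contains all interior cells for $w$ and for $w+h$. Let $V_j$ be the volume of the cell of $z_j$ in this ball at $w$, so that $V_j\to\infty$ as $M\to\infty$. Apply Lemma \ref{lem:tangent} on the ball, extending $h$ by zero on the boundary sites. For interior sites this gives the tangent bound. As before, when $\widehat q\le G$ it implies $r_i\le\widehat q_i^{\,2}/G_i$.

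For a boundary site, the predicted change is $p_j=-\sum_{i\in S}a_{ij}h_i$, which does not depend on $M$. For large $M$ we have $p_j\le V_j$, so its true change is at most $p_j+p_j^2/V_j$. Over all sites together, both the true and the predicted changes sum to zero. Hence
\[
\sum_{i\in S}r_i\ge-\sum_jp_j^2/V_j .
\]
The left side does not depend on $M$. Letting $M\to\infty$ gives $\sum_{i\in S}r_i\ge0$, and therefore $\|(-r)_+\|_1\le\|r_+\|_1\le\sum_i\widehat q_i^{\,2}/G_i$.
\end{proof}

The revival step must also change, since the boundary values are fixed. The proof of the next lemma is in Appendix \ref{sec:deferred}.

\begin{lem}[revival with fixed boundary]\label{lem:revive-ma}
There is an explicit $\theta\in(0,1]$ with $\log(1/\theta)=O(L)$ for which the following holds. Given $w$ with $\|G(w)\|_1\le3$, one tightening yields finite weights $w'=\text{\textsc{Revive}}(w)$ such that $G(w')\ge\max\{G(w),\theta\}$ and $\|G(w')\|_1\le\|G(w)\|_1+\gamma$.
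\end{lem}

We define the parameters by \eqref{eq:params} with this value of $\theta$. The proofs of Lemmas \ref{lem:step} and \ref{lem:potential} then apply unchanged. It remains to control the mass in excess of the schedule, which conservation handled for us in Section \ref{sec:ot}.

\begin{proof}[Proof of Theorem \ref{thm:ma}]
Initially all interior sites are deleted and the error is $1$. Consider a phase that starts with error $E\le1$. Then $\|g\|_1\le2$, so Lemma \ref{lem:revive-ma} applies. Let
\[
X=\|(G(w)-s(t))_+\|_1,\qquad X_0=\|(g-\nu)_+\|_1=E-\|\delta\|_1 .
\]
Right after revival we have $X\le X_0+\gamma$, because $s\ge b$ and $g-b=(g-\nu)_+$.

In a regular step, Lemma \ref{lem:step} with $\beta=\lambda$ shows that each live site satisfies
\[
G_i'-s_i'\le(G_i-s_i)-\lambda(G_i-s_i)_++r_i^+ .
\]
Hence $X'\le(1-\lambda)X+\|r^+\|_1$.

Deleting a site $i$ increases $X$ by at most the mass of its cell, which is less than $\nu_i/2$. That site contributes $\nu_i/2$ to $\Phi$ for the rest of the phase. So the total increase caused by deletions so far is at most the current value of $\Phi$. By Lemma \ref{lem:potential}, as long as all previous steps were regular,
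\begin{equation}\label{eq:excess}
X\le\exp(-(t-t_0))\,X_0+\gamma+\frac{E}{100}+\frac{E}{50}.
\end{equation}
In particular $X\le2E$ after the deletions of the current step. Then $\beta^2\|e\|_1=\lambda^2X\le2\lambda^2E$ and $\|G\|_1\le\|s\|_1+X\le3$, so this step is regular too. By induction, all steps are regular. The systems in line \ref{line:solve} are solvable by Lemma \ref{lem:cond}.

At $t=1/2$ the exponential factor in \eqref{eq:excess} is less than $0.62$. Using \eqref{eq:short}, the new error is at most
\[
\|\nu-s\|_1+\|f\|_1+X\le\frac{\|\delta\|_1}2+\frac{E}{25}+0.62\,X_0+\frac{E}{400}+\frac{3E}{100}\le\frac34E .
\]
The number of phases and steps is bounded as in Theorem \ref{thm:ot}.
\end{proof}

\section{Discussion and Outlook}

For log-concave sources, computing a power diagram with prescribed masses is no harder than computing polylogarithmically many power diagrams and solving as many Laplacian systems. Our results leave several questions open.

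\begin{itemize}
\item \textbf{Other densities:} The tangent bound needs a convex domain and a log-concave density, and we prove nothing beyond that case. Is there a nearly linear time algorithm for a nonconvex polygon, or for a piecewise constant density of bounded contrast?
\item \textbf{The usual damped method:} Our bounds rely on deleting sites. Does the algorithm of \cite{KMT19}, which keeps every cell, need polynomially many steps in the worst case?
\item \textbf{Minkowski's problem:} The facet areas of a polytope are also log-concave in its support numbers. However, the conservation law there is a vector identity, and the Jacobian is indefinite. Can a three-dimensional polytope be reconstructed from its facet normals and areas in nearly linear time?
\item \textbf{Precision and constants:} We have not analyzed finite precision arithmetic, nor optimized the constants or the logarithmic factors. An adaptive choice of $\tau$, guided by the observed value of $\Phi$, may give a more practical method.
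\end{itemize}

\appendix

\section{Deferred Proofs}\label{sec:deferred}

Both revival routines start by computing
\[
\widetilde w_i=\min_{x\in\Omega}\big(u_w(x)-\ip{x}{y_i}\big)\qquad(i=1,\dots,n).
\]
Each new plane lies below $u_w$ on $\Omega$ and touches it, and $\widetilde w\ge w$. Therefore $u_{\widetilde w}=u_w$ on $\Omega$. Every cell $C_i(\widetilde w)$ is nonempty and contains $C_i(w)$.

\begin{proof}[Proof of Lemma \ref{lem:revive}]
Let $v_i=-\|y_i\|^2/2$. These weights define the Voronoi diagram, so $C_i(v)$ contains the ball $B(y_i,\sigma/2)\subseteq\Omega$. Put
\[
\eta=\frac{\gamma}{d+\ln\kappa},\qquad w'=(1-\eta)\widetilde w+\eta v,\qquad\theta=\frac1\kappa\Big(\frac{\eta\sigma}{2}\Big)^d .
\]
By Fact \ref{fact},
\[
C_i(w')\supseteq(1-\eta)C_i(\widetilde w)+\eta B(y_i,\sigma/2).
\]
In particular, $C_i(w')$ contains a ball of radius $\eta\sigma/2$. Since $\min\rho\ge1/(\kappa\vol B(0,1))$, its mass is at least $\theta$.

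The cell also contains $(1-\eta)C_i(w)+\eta y_i$. Log-concavity gives $\rho((1-\eta)x+\eta y_i)\ge\kappa^{-\eta}\rho(x)$. By a change of variables,
\[
G_i(w')\ge(1-\eta)^d\kappa^{-\eta}G_i(w)\ge(1-\eta d-\eta\ln\kappa)G_i(w)=(1-\gamma)G_i(w).\qedhere
\]
\end{proof}

For \texttt{MA} we need a priori bounds. Let $W=U+3\sqrt d$ and $M=3W/\sigma$. We use the fact that a ball of radius $a$ contains a cube of volume $(2a/\sqrt d)^d$.

\begin{lem}\label{lem:apriori}
In \texttt{MA}, every $x\in C_i(w)$ satisfies $\sigma\|x\|\le w_i+U$. If $\|G(w)\|_1\le3$, then $w_i\le W$ for all $i$.
\end{lem}

\begin{proof}
Since $B(y_i,\sigma)\subseteq P\subseteq B(0,1)$,
\[
\ip{x}{y_i}+\sigma\|x\|-U\le u_\partial(x)\le\|x\|+U .
\]
The left inequality and $\ell_i(x)\ge u_\partial(x)$ give the first claim. The union of the interior cells contains $\{\ell_i\ge u_\partial\}$. By the right inequality, this set contains $B(0,(w_i-U)/2)$. If $w_i>W$, that ball has volume greater than $3^d$.
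\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:revive-ma}]
The minimum defining $\widetilde w_i$ is attained because $y_i$ lies in the interior of $P$. By Lemma \ref{lem:apriori}, $\widetilde w_i\le u_w(0)\le W$. Put
\[
\eta=\frac{\gamma\sigma}{nm(2M)^{d-1}},\qquad w_i'=\widetilde w_i+\frac\eta2\big(1-\|y_i\|^2\big),\qquad\theta=\Big(\frac{\eta\sigma}{\sqrt d}\Big)^d .
\]
Let $x\in C_i(\widetilde w)$ and $v\in B(y_i,\sigma/2)$. For every other site $p$, interior or boundary, $v$ is at least as close to $y_i$ as to $p$. Thus
\[
\ip{v}{y_i}+\tfrac12(1-\|y_i\|^2)\ge\ip{v}{p}+\tfrac12(1-\|p\|^2)\ge\ip{v}{p}.
\]
Multiply this by $\eta$ and add it to the inequality between $y_i$ and $p$ that holds at $x$. We use the middle expression when $p$ is interior, and the last one when $p$ is a boundary site. The result is $x+\eta v\in C_i(w')$. Hence $C_i(w')$ contains a translate of $C_i(w)$ and a ball of radius $\eta\sigma/2$, which proves $G(w')\ge\max\{G(w),\theta\}$.

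Now let $x$ lie in an interior cell for $w'$, but in none for $w$. Then $u_w(x)=u_\partial(x)=\ip{x}{z_j}-\phi_j$ for some $j$. For the index $i$ with $x\in C_i(w')$ we have
\[
0\le(\ip{x}{z_j}-\phi_j)-(\ip{x}{y_i}+\widetilde w_i)\le\eta .
\]
So $x$ lies in one of $nm$ slabs of width at most $\eta/\sigma$. It also lies in $B(0,M)$, by Lemma \ref{lem:apriori} and $w_i'\le W+1$. The volume of all such points is at most $nm(\eta/\sigma)(2M)^{d-1}=\gamma$.
\end{proof}

\section{Using Convex Hull Algorithms and Fast SDD Solvers}\label{sec:solver}

We first show that the linear systems are sufficiently well conditioned. The tangent bound supplies the isoperimetric estimate that this requires.

\begin{lem}\label{lem:cond}
Suppose that all live masses are at least $\mu:=t_0\eps/(4n)$, and that $\|G\|_1\le3$. For \texttt{OT}, the kernel of $H$ consists of the constant vectors. For \texttt{MA}, $H$ is nonsingular. In both cases the nonzero eigenvalues of $H$ lie between $2^{-O(L)}$ and $2^{O(L)}$.
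\end{lem}

The hypothesis holds in every step of the algorithm, since $G_i\ge t\nu_i/2$ after the deletions.

\begin{proof}
For \texttt{OT}, we have $\max\rho\le\kappa R^d/\vol B(0,1)$, and all faces lie in the unit ball. For \texttt{MA}, the faces of the interior cells lie in $B(0,M)$ by Lemma \ref{lem:apriori}. In both cases the relevant sites are at distance at least $\sigma$. So $a_{ij}\le2^{O(L)}$, which gives the upper bound.

For a nonempty set $T\subseteq S$, let $c_T=1_T^\top H1_T$ be the weight of the edges leaving $T$. For $i\in T$ we have $(H1_T)_i\le c_T$. Lemma \ref{lem:tangent} therefore gives, for every $A>0$,
\begin{equation}\label{eq:cut}
\sum_{i\in T}G_i(w+A1_T)\le\exp(Ac_T/\mu)\sum_{i\in T}G_i(w).
\end{equation}

For \texttt{OT}, let $T\ne S$. All live cells are nonempty and $|\ip{x}{y_i-y_j}|\le1$ on $\Omega$, so the live weights differ by at most $1$. With $A=3$, the cells of $T$ cover $\Omega$. Then \eqref{eq:cut} yields $1\le\exp(3c_T/\mu)(1-\mu)$, and so $c_T\ge\mu^2/3$.

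For \texttt{MA}, all live and boundary weights lie in $[-W,W]$ by Lemma \ref{lem:apriori}. With $A=4W$, the cells of $T$ cover $B(0,W)$, whose volume is at least $6$. Then \eqref{eq:cut} yields $6\le3\exp(4Wc_T/\mu)$, and so $c_T\ge\mu/(6W)$.

Let $v$ be a unit vector on $S$. For \texttt{OT}, assume that it is orthogonal to the constants. For \texttt{MA}, extend it by zero on the boundary sites. Its values span an interval of length at least $n^{-1/2}$, so two consecutive values differ by at least $n^{-3/2}$. Every edge of the cut at this gap contributes at least $a_{ij}n^{-3}$ to $v^\top Hv$. Taking for $T$ a side of the cut without boundary sites, we get $v^\top Hv\ge c_T/n^3\ge2^{-O(L)}$.
\end{proof}

We use the following result of Spielman and Teng.

\begin{thm}[\cite{ST14}]\label{thm:st}
Let $H$ be an $n\times n$ SDD matrix with $k$ nonzero entries, let $q$ be in its range, and let $\zeta\in(0,1/2)$. In expected time $k\log^{O(1)}n\cdot\log(1/\zeta)$ one can compute a vector $h$ that, with constant probability, satisfies $\|h-H^+q\|_H\le\zeta\|H^+q\|_H$.
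\end{thm}

\begin{proof}[Proof of Corollary \ref{cor:time}]
The epigraph of $u_w$ over $\Omega$ is an intersection of at most $N$ halfspaces in $\R^{d+1}$. Its triangulated boundary has size $O(N^{\lceil d/2\rceil})$, and it can be computed in time $O(N\log N+N^{\lceil d/2\rceil})$ \cite{Cha93}. The cells and their common faces are projections of faces of this polyhedron. Summing volumes of simplices gives $G$ and $H$ within the same time bound, and $H$ has $O(N^{\lceil d/2\rceil})$ nonzero entries. One such computation also identifies the boundary sites that are discarded in \texttt{MA}.

A tightening minimizes $n$ linear functions over this polyhedron. For $d=2$, each minimum is an extreme point query on the convex hull of its vertices, which takes time $O(\log N)$ after $O(N\log N)$ preprocessing \cite{DK90}. For $d\ge3$, each is a linear program in fixed dimension and takes time $O(N)$ \cite{Meg84}. The total $O(N^2)$ is within our budget.

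Finally, the output of Theorem \ref{thm:st} satisfies
\[
\|Hh-q\|_2\le\zeta\sqrt{\lambda_{\max}/\lambda_{\min}}\,\|q\|_2,
\]
where $\lambda_{\min}$ and $\lambda_{\max}$ are the extreme nonzero eigenvalues of $H$. We have $\|q\|_2\le4$, and every tolerance in line \ref{line:solve} is at least $2^{-O(L)}$. By Lemma \ref{lem:cond}, a value of $\zeta$ with $\log(1/\zeta)=O(L)$ suffices. We check the residual and repeat the solve if it is too large, so the output is always correct. Multiplying by the number of steps in Theorems \ref{thm:ot} and \ref{thm:ma} completes the proof.
\end{proof}

\end{document}
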